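# The codimension of the Andreotti–Mayer loci and of the triple-point loci of theta divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the lower bound $\binom{k+2}{2}$ conjectured by Ciliberto and van der Geer for the codimension of the components of the Andreotti–Mayer locus $N_{g,k}$ with generic endomorphism ring $\mathbb Z$. We also prove three conjectures of Grushevsky and Salvati Manni on triple points of theta divisors. In particular, the locus where the theta divisor is singular at an odd two-torsion point has pure codimension $g$ for every $g\ge3$. The main tool is a sharp bound on the families of degenerate quadrics conormal to a Hodge generic subvariety of $\mathcal A_g$.

## 1. Introduction

Let $\mathcal A_g$ be the moduli space of complex principally polarized abelian varieties (ppavs) $(A,\Theta)$ of dimension $g$, and let $\mathcal X_g$ be the universal family. Write $\operatorname{Sing}_3\Theta$ for the set of points of multiplicity at least $3$. Put
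$$N_{g,k}=\{\dim\operatorname{Sing}\Theta\ge k\},\qquad G_{g,k}=\{\dim\operatorname{Sing}_3\Theta\ge k\}.$$

### Andreotti–Mayer loci

Andreotti and Mayer [AM] showed that the Jacobian locus is a component of $N_{g,g-4}$ and that the hyperelliptic locus is a component of $N_{g,g-3}$.

Ciliberto and van der Geer [CG2, Conjecture 1.1] made the following conjecture for $1\le k\le g-3$. Every component of $N_{g,k}$ whose very general member has endomorphism ring $\mathbb Z$ has codimension at least $\binom{k+2}2$. Moreover, equality holds only in the two examples above.

The best previous general bounds were linear in $k$: the codimension is at least $k+2$, and at least $k+3$ if $k>g/3$ [CG1]. The conjecture was proved for $k=1$ in [CG2]. For $k=g-3$ it follows from the recent characterization of hyperelliptic Jacobians by Meng–Popa [MP] and Huang–Jiang [HJ], which builds on work of Chen [Ch]. For $k=2$, even the bound $5$ for components with simple general member was left as a conjecture by Grushevsky and Hulek [GH].

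**Theorem 1.** *Let $1\le k\le g-3$. Let $N$ be an irreducible component of $N_{g,k}$ of codimension $c$ in $\mathcal A_g$, and let $A$ be a very general member of $N$.*

*(a) If $\operatorname{End}A=\mathbb Z$, then $c\ge\binom{k+2}2$.*

*(b) In all cases $c\ge\min\{\binom{k+2}2,\,g-1\}$. If $A$ is simple, then $c\ge\min\{\binom{k+2}2,\,g^2/4\}$.*

*(c) If $g\ge\binom{k+2}2+3$, then $c>\binom{k+2}2$.*

Part (a) is the conjectured bound for all $g$ and $k$. Part (b) proves the conjecture of [GH], with $6$ in place of $5$. By (c), the whole conjecture of [CG2], including the equality clause, holds for each $k$ and all but finitely many $g$.

We do not classify the cases of equality when $g\le\binom{k+2}2+2$. The earlier formulation of the conjecture in [CG1] assumes only that $A$ is simple. For simple $A$ with extra endomorphisms we obtain only (b) and (c).

### Triple points

Let $I_g\subset G_{g,0}$ be the locus where $\Theta$ is singular at an odd two-torsion point. Grushevsky and Salvati Manni conjectured the three statements below [GS2, Conjectures 4, 2 and 1].

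Previously it was known that $\operatorname{codim}G_{g,k}\ge k+3$, and that the codimension is at least $g$ when the tangent cone is a cubic with empty vertex [CG2]. The statement about $I_g$ was known for $g\le5$, by Casalaina-Martin and Friedman [CF, CM]; see also [GH].

**Theorem 2.** *Let $g\ge3$.*

*(a) Every component of $G_{g,k}$ has codimension at least $g+k$ in $\mathcal A_g$.*

*(b) The singular locus of the universal theta divisor has codimension $2g$ in $\mathcal X_g$.*

*(c) The locus $G_{g,0}$ has codimension $g$, and $I_g$ has pure codimension $g$.*

### The method

We start from the idea of [GS1]. By the heat equation, the tangent cone at a double point of $\Theta$ is a conormal vector to a locus in $\mathcal A_g$, so its rank can be studied through the geometry of that locus. In [GS1], a rank one degeneration and the Gauss map show that this quadric is generically nondegenerate along the theta-null divisor. We extend that nondegeneracy statement to all Hodge generic subvarieties.

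**Theorem 3.** *Let $N\subset\mathcal A_g$ be a Hodge generic subvariety of codimension $c$, and let $0\le s<g$. At almost every point of $N$, the cone of conormal quadrics of corank $s$ is empty or has dimension at most $c-\binom{s+1}2$.*

A $k$-dimensional family of double points typically gives a $(k+1)$-dimensional cone of quadrics of corank $k$. The conjectured bound is then $\binom{k+1}2+(k+1)$.

Theorem 3 follows from a symplectic dimension count and the Ax–Schanuel theorem. Related uses of Ax–Schanuel as a transversality statement appear in [ACZ, GMST]. Conormal quadrics go back to [AM], and polar quadrics and the variation of their vertices are used in [CG1, CG2]. The proof of Theorem 1(c) uses the degeneration of [Mu, GS1, CG2].

## 2. Preliminaries

Subvarieties are closed, irreducible and algebraic. We pass without comment to a level cover on which $\mathcal X_g$ and the universal theta divisor exist. Put $D_g=\binom{g+1}2=\dim\mathcal A_g$.

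A *branch* of a subvariety $N\subset\mathcal A_g$ is a nonempty connected open subset $M$ of the smooth locus of its preimage in the Siegel space $\mathbb H_g$. Branches in $\mathbb H_g\times\mathbb C^g$ of subvarieties of $\mathcal X_g$ are defined in the same way. The conormal space at $\tau\in M$ is
$$C_\tau=\{Q=Q^T:\ \operatorname{tr}(Qa)=0\text{ for all }a\in T_\tau M\}.$$
Let $C_\tau^s\subset C_\tau$ be the set of matrices of corank exactly $s$.

A point is *Hodge generic* if its Mumford–Tate group is $\mathrm{GSp}_{2g}$. The corresponding abelian variety has endomorphism ring $\mathbb Z$, so it is simple. A subvariety is Hodge generic if it contains such a point. In that case almost every point of every branch is Hodge generic.

We use the following known results.

**(AS)** [MPT, Theorem 1.1] Let $N\subset\mathcal A_g$ have codimension $c$ and preimage $\widetilde N\subset\mathbb H_g$. Let $Y\subset\mathbb H_g$ be an irreducible algebraic subvariety. Every analytic component of $Y\cap\widetilde N$ of dimension greater than $\dim Y-c$ maps into a proper weakly special subvariety of $\mathcal A_g$.

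Since the adjoint group of $\mathrm{GSp}_{2g}$ is simple, a proper weakly special subvariety through a Hodge generic point is a point. Hence
$$\dim_\tau(Y\cap\widetilde N)\le\max\{0,\ \dim Y-c\}\quad\text{for Hodge generic }\tau\in Y\cap\widetilde N.\tag{1}$$

**(G)** Let $Z$ be a proper subvariety of a simple abelian variety. Its stabilizer is finite, so its Gauss map $z\mapsto T_zZ$ is generically finite [Ab]. If $\dim Z>0$, then $Z-Z$ generates the abelian variety, so no nonzero invariant holomorphic $1$-form restricts to zero on $Z$.

**(EL)** [Ko; EL, Corollary 2] One has $\dim\operatorname{Sing}_3\Theta\le g-3$. Equality forces $(A,\Theta)$ to be a product of at least three ppavs.

**(C)** [GMST, Theorem A] A compact Hodge generic subvariety of $\mathcal A_g$ has dimension at most $g-1$. This is used only for Theorem 1(c).

We also need standard estimates for subvarieties that are not Hodge generic.

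**Lemma 4.** *Let $g\ge2$. Let $N\subset\mathcal A_g$ be a subvariety of codimension $c$ that is not Hodge generic, and let $A$ be a very general member.*

*(i) If $\operatorname{End}A=\mathbb Z$, then $\dim N\le2g-2$, that is, $c>\binom{g-1}2$.*

*(ii) If $A$ is simple and $\operatorname{End}A\ne\mathbb Z$, then $c\ge g^2/4$.*

*(iii) If $A$ has an abelian subvariety of dimension $h$ with $0<h<g$, then each branch of $N$ lies in $\gamma(\mathbb H_h\times\mathbb H_{g-h})$ for some $\gamma\in\mathrm{Sp}_{2g}(\mathbb Q)$. Thus $c\ge h(g-h)$.*

*In particular $c\ge g-1$, and $c\ge2g-4$ unless $A$ contains an elliptic curve.*

*Proof.* The Hodge tensors of $A$ remain Hodge along a branch through $A$. Together with Poincaré reducibility, this gives (iii).

(ii) If $\operatorname{End}A\otimes\mathbb Q$ has a Rosati-symmetric element outside $\mathbb Q$, that element generates a totally real field of degree $\nu\ge2$. The deformations preserving this field have dimension $\nu D_{g/\nu}\le g^2/4+g/2$. Otherwise a nonzero antisymmetric element generates an imaginary quadratic field. The deformations preserving it have dimension $p(g-p)\le g^2/4$ for some $p$. In both cases $c\ge g^2/4$.

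(i) The complexified Lie algebra $\mathfrak g\subsetneq\mathfrak{sp}_{2g}$ of the Hodge group is semisimple and acts irreducibly on $V=H^1(A,\mathbb C)$. We have $\dim N\le\delta:=\dim\mathfrak g^{-1,1}$. Write $V=V_1\otimes\dots\otimes V_t$ according to the simple factors of $\mathfrak g$.

The Hodge grading operator has only two eigenvalues on $V$, so it lies in a single factor. By minimality of the Hodge group, the Galois group permutes the factors transitively. So all $V_i$ have the same dimension $d$. If $t\ge2$, then $\delta\le d^2/4\le g/2\le 2g-2$.

If $t=1$, the classification of Satake and Deligne [De, §1.3] leaves at most the following possibilities.

| $V$ | $2g$ | $\delta$ |
|---|---|---|
| $\bigwedge^j\mathbb C^{2j}$ for $\mathfrak{sl}_{2j}$, $j\ge3$ | $\binom{2j}{j}$ | $2j-1$ |
| spin for $\mathfrak{so}_{2l+1}$, $l\ge3$ | $2^l$ | $2l-1$ |
| half-spin for $\mathfrak{so}_{2l}$, $l\ge4$ | $2^{l-1}$ | $2l-2$ |

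In each case $\delta\le2g-2$.

Finally, both $\binom{g-1}2+1$ and $g^2/4$ are at least $\max\{g-1,2g-4\}$. Also $h(g-h)\ge g-1$, and $h(g-h)\ge 2g-4$ for $2\le h\le g-2$. ∎

## 3. Conormal quadrics: proof of Theorem 3

Fix a branch $M$ of $N$ and put $r=g-s$. Consider the analytic set
$$E=\{(\tau,U)\in M\times\operatorname{Mat}_{g\times r}(\mathbb C):\ \operatorname{rk}U=r,\ UU^T\in C_\tau\}.$$
The map $U\mapsto UU^T$ is a principal $\mathrm O_r(\mathbb C)$-bundle over the symmetric matrices of rank $r$. So the fibre $E_\tau$, if nonempty, has dimension $\dim C^s_\tau+\binom r2$.

Write $E$ as a countable union of connected complex manifolds on each of which the projection to $M$ has constant rank. The pieces on which the projection is not a submersion have images of measure zero. Let $\tau\in M$ be a Hodge generic point outside these images.

Suppose that $C_\tau^s$ is nonempty, of dimension $e$. Since it is a cone of nonzero matrices, $e\ge1$. Choose a piece $E'$ whose fibre over $\tau$ has dimension $e+\binom r2$, and a point $(\tau,U_0)\in E'$. Then
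$$\dim E'=D_g-c+e+\tbinom r2.$$

Define
$$\Phi:E'\to\operatorname{Mat}_{g\times r}\times\operatorname{Mat}_{g\times r},\qquad(\sigma,U)\mapsto(U,P)=(U,\sigma U).$$
On the target consider the $1$-form $\alpha=\operatorname{tr}(U^TdP-P^TdU)$. Its differential is a symplectic form. Since $\sigma$ is symmetric and $UU^T$ is conormal to $M$,
$$\Phi^*\alpha=\operatorname{tr}(U^T\,d\sigma\,U)=\operatorname{tr}(UU^Td\sigma)=0.$$
Hence the image of $d\Phi$ is isotropic at every point, and $\Phi$ has rank at most $gr$. Every fibre of $\Phi$ therefore has dimension at least $\dim E'-gr$ at each of its points. Using $gr-\binom r2=D_g-\binom{s+1}2$, we find
$$\dim E'-gr=\tbinom{s+1}2-c+e.$$

The fibre through $(\tau,U_0)$ embeds in $M\cap Y$, where
$$Y=\{\sigma\in\mathbb H_g:\ \sigma U_0=\tau U_0\}.$$
This is the intersection of $\mathbb H_g$ with an affine space of dimension $\binom{s+1}2$. It is convex, hence irreducible. By (1),
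$$\tbinom{s+1}2-c+e\le\max\left\{0,\ \tbinom{s+1}2-c\right\}.$$
Since $e\ge1$, the left side exceeds the second entry of the maximum. It is therefore at most $0$, which says that $e\le c-\binom{s+1}2$. ∎

## 4. Singularities of solutions of the heat equation

A *heat solution* is a holomorphic function $f$ on $\mathbb H_g\times\mathbb C^g$ such that, for every symmetric matrix $a$, the derivative in $\tau$ in the direction $a$ satisfies
$$4\pi i\,\partial_af=\operatorname{tr}(a\operatorname{Hess}_zf).$$
The Riemann theta function $\theta$ is a heat solution. So is every $z$-derivative of a heat solution.

If $f(\tau,\cdot)\equiv0$ for one $\tau$, then all $\tau$-derivatives of $f$ vanish there, and so $f\equiv0$.

**Proposition 5.** *Let $\mathcal W\subset\mathcal X_g$ be a subvariety whose image $N\subset\mathcal A_g$ is Hodge generic of codimension $c$. Put $k=\dim\mathcal W-\dim N$. Let $f\not\equiv0$ be a heat solution, and let $m$ be the minimum of $\operatorname{mult}_zf(\tau,\cdot)$ over the points $(\tau,z)$ of a branch $W$ of $\mathcal W$.*

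*(a) If $m\ge2$, then $c\ge\binom{k+2}2$.*

*(b) If $m\ge3$, then $c\ge g+\binom{k+1}2$.*

*Proof.* Shrink $W$ so that the multiplicity equals $m$ everywhere and $W$ maps submersively onto a branch $M$ of $N$. Choose a Hodge generic $\tau\in M$ at which Theorem 3 holds for all $s$.

The fibre $W_\tau$ is locally a lift of a $k$-dimensional subvariety of the simple abelian variety $A_\tau$. We have $k<g$, because $f(\tau,\cdot)\not\equiv0$. By (G), there is a connected open set $Z\subset W_\tau$ on which $z\mapsto T_zZ$ is injective.

Suppose that $h$ is a heat solution with $h=0$ and $\nabla_zh=0$ on $W$. Differentiate $h=0$ along $W$ and use the heat equation. Then differentiate $\nabla_zh=0$ along $Z$. This gives
$$\operatorname{Hess}_zh(\tau,z)\in C_\tau,\qquad T_zZ\subset\ker\operatorname{Hess}_zh(\tau,z)\qquad(z\in Z).\tag{2}$$

*The case $m=2$.* Put $Q_z=\operatorname{Hess}_zf(\tau,z)\ne0$. Shrink $Z$ so that $Q_z$ has constant corank $s$. By (2), $s\ge k$.

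If $s\ge k+1$, Theorem 3 gives $c\ge1+\binom{k+2}2$.

If $s=k$, then $\ker Q_z=T_zZ$, and this kernel determines $z$. So $(\lambda,z)\mapsto\lambda Q_z$ is an injective holomorphic map $\mathbb C^*\times Z\to C_\tau^k$. Theorem 3 gives $c\ge(k+1)+\binom{k+1}2=\binom{k+2}2$.

*The case $m\ge3$.* After shrinking $Z$, choose a $z$-derivative $h$ of $f$ of order $m-3$ whose multiplicity is exactly $3$ along $Z$. Its multiplicity is at least $3$ along $W$. For $v\in\mathbb C^g$ put
$$Q_{z,v}=\operatorname{Hess}_z(\partial_vh)(\tau,z).$$
By (2), $Q_{z,v}\in C_\tau$.

Let $K_z$ be the kernel of the linear map $v\mapsto Q_{z,v}$. By symmetry of third derivatives, $K_z$ is also the common kernel of the matrices $Q_{z,v}$. So $K_z\supset T_zZ$.

Let $s<g$ be the least corank of any $Q_{z,v}$. It is attained on a nonempty open set $\Omega\subset Z\times\mathbb C^g$. For $(z,v)\in\Omega$ we have $k\le\dim K_z\le s$.

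If $s\ge k+1$, fix $z$ and vary $v$. This shows that $\dim C^s_\tau\ge g-\dim K_z\ge g-s$. Hence
$$c\ge g-s+\tbinom{s+1}2=g+\tbinom s2\ge g+\tbinom{k+1}2.$$

If $s=k$, then $\ker Q_{z,v}=K_z=T_zZ$ on $\Omega$. So $Q_{z,v}$ determines $z$, and it determines $v$ modulo $K_z$. The map $\Omega\to C^k_\tau$ therefore has $k$-dimensional fibres, and $\dim C^k_\tau\ge g$. Again $c\ge g+\binom{k+1}2$.

This proves (b). Since $g\ge k+1$, it also completes the proof of (a). ∎

**Proof of Theorem 1(a) and (b).** Some component $\mathcal W$ of the family of singular loci over $N$ dominates $N$ with general fibre of dimension at least $k$. If $N$ is Hodge generic, Proposition 5(a) with $f=\theta$ gives $c\ge\binom{k+2}2$.

If $N$ is not Hodge generic and $\operatorname{End}A=\mathbb Z$, then Lemma 4(i) gives $c>\binom{g-1}2\ge\binom{k+2}2$. This proves (a). The remaining assertions of Lemma 4 give (b). ∎

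## 5. Triple points: proof of Theorem 2

**(a)** Let $N\subset\mathcal A_g$ be a subvariety of codimension $c$ whose general member has $\dim\operatorname{Sing}_3\Theta=k\ge0$. It suffices to show that $c\ge g+k$. Suppose that $c\le g+k-1$.

By (EL), $k\le g-3$. Products of three ppavs form a locus of codimension $2g-3$, so (EL) also excludes $k=g-3$. Thus
$$k\le g-4,\qquad c\le2g-5.$$
By Proposition 5(b), $N$ is not Hodge generic. By Lemma 4, a branch $M$ of $N$ lies in $\gamma(\mathbb H_1\times\mathbb H_{g-1})$ for some $\gamma\in\mathrm{Sp}_{2g}(\mathbb Q)$.

*Step 1: the general member of $N$ is a product of ppavs $E\times B$ with $\dim E=1$.*

The group $\mathrm{Sp}_{2g}(\mathbb Z)$ acts transitively on rational Lagrangian subspaces. After changing the branch, we may therefore assume that $\gamma\tau=R\tau R^T+S$, with $R\in\mathrm{GL}_g(\mathbb Q)$ and $S$ rational and symmetric. Then
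$$f(\tau,z)=\theta(R\tau R^T+S,\,Rz)$$
is a heat solution.

Choose a component of the family of triple points that dominates $N$ with $k$-dimensional general fibre. Choose a small branch $W$ of it that maps submersively to $M$. The codimension of $W$ in $\mathbb H_g\times\mathbb C^g$ is $c+g-k\le2g-1$.

The map $(\tau,z)\mapsto(\gamma\tau,Rz)$ induces a finite algebraic Hecke correspondence on $\mathcal X_g$. After shrinking $W$, its inverse image $W'$ is therefore a branch of a subvariety $\mathcal W'\subset\mathcal X_1\times\mathcal X_{g-1}$. The codimension of $\mathcal W'$ in this product is at most $(2g-1)-(g-1)=g$.

Take a general point of $W'$, with first coordinates $(\sigma,w)\in\mathbb H_1\times\mathbb C$. The fibre of $\mathcal W'\to\mathcal X_1$ through this point gives a subvariety $\mathcal W''\subset\mathcal X_{g-1}$ of codimension at most $g$. It has a branch $W''$ in the corresponding slice of $W'$.

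The general fibre of $\mathcal W''$ over its image $N''\subset\mathcal A_{g-1}$ has dimension at most $k$. Therefore
$$\operatorname{codim}N''\le g-(g-1)+k\le g-3.$$
By Lemma 4 in dimension $g-1$, the subvariety $N''$ is Hodge generic.

The function
$$f_0(\tau',z')=f\big(\operatorname{diag}(\sigma,\tau'),(w,z')\big)$$
is a heat solution in dimension $g-1$, of multiplicity at least $3$ along $W''$. If $f_0\not\equiv0$, Proposition 5(b) gives $\operatorname{codim}N''\ge g-1$, a contradiction.

So $f_0\equiv0$. The theta divisor of a general member of $N$ then contains a translate of an abelian subvariety of dimension $g-1$. By the decomposition theorem [BL, Theorem 4.3.1], the components of a theta divisor are the pullbacks of the theta divisors of the indecomposable factors. Hence one factor is an elliptic curve.

*Step 2: products are excluded.*

The factors $(B,\Xi)$ sweep out a subvariety $N_B\subset\mathcal A_{g-1}$ of codimension at most $c-(g-1)\le k\le g-4$. By Lemma 4 it is Hodge generic. With the theta divisor of $E$ placed at $0$,
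$$\operatorname{Sing}_3\Theta=(\{0\}\times\operatorname{Sing}\Xi)\cup(E\times\operatorname{Sing}_3\Xi).$$
By Proposition 5(b), $\operatorname{Sing}_3\Xi$ is empty for general $B\in N_B$. So $\dim\operatorname{Sing}\Xi\ge k$. Proposition 5(a) now gives $\operatorname{codim}N_B\ge\binom{k+2}2>k$. This contradiction proves (a).

**(c)** The locus $I_g$ is nonempty: it contains the product of an elliptic curve with any $(g-1)$-dimensional ppav having a vanishing even theta constant. On a level cover, $I_g$ is the union of the zero loci of the gradients at $z=0$ of the odd theta functions. Each gradient gives $g$ equations, so every component has codimension at most $g$. By parity, $I_g\subset G_{g,0}$. Now apply (a) with $k=0$.

**(b)** By the heat equation, the singular locus of the universal theta divisor is the union of the sets $\operatorname{Sing}_3\Theta$. By (a), a component with $k$-dimensional general fibre has codimension at least $(g+k)+(g-k)=2g$. The singular odd two-torsion points over $I_g$ attain this value. ∎

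## 6. The strict inequality: proof of Theorem 1(c)

We use induction on $k$. Suppose that a component $N$ of $N_{g,k}$ has codimension $c\le\binom{k+2}2\le g-3$. By Lemma 4, $N$ is Hodge generic. By part (a), $c=\binom{k+2}2$.

For $k=1$, the main theorem of [CG2] says that a component of codimension $3$ with generic endomorphism ring $\mathbb Z$ exists only for $g=4,5$. Here $g\ge6$, so we may assume that $k\ge2$.

*Step 1: the closure of $N$ meets the rank one boundary.*

Suppose that the closure of $N$ in the Satake compactification misses the stratum $\mathcal A_{g-1}$. Its boundary then has dimension at most
$$D_{g-2}=D_g-2g+1<\dim N-g.$$
Cut the closure by $\dim N-g$ general hypersurfaces through a Hodge generic point of $N$. The result misses the boundary, so it contains a compact Hodge generic subvariety of dimension at least $g$. This contradicts (C).

So the closure of $N$ meets the boundary divisor of Mumford's partial compactification [Mu]. That divisor is finitely covered by $\mathcal X_{g-1}$. We obtain a subvariety $\mathcal B\subset\mathcal X_{g-1}$ of codimension $c$ with the following property. For every $(\tau',b)$ over $\mathcal B$, there are period matrices over $N$ of the form
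$$\tau_n=\begin{pmatrix}\tau'_n&b_n\\ b_n^T&t_n\end{pmatrix},\qquad(\tau'_n,b_n)\to(\tau',b),\quad\operatorname{Im}t_n\to\infty.$$
By density, we may take every $\tau_n$ to be Hodge generic.

Let $N'\subset\mathcal A_{g-1}$ be the image of $\mathcal B$, and let $c'\le c\le g-3$ be its codimension. By Lemma 4, $N'$ is Hodge generic. Fix a very general $(B,\Xi)\in N'$ with period matrix $\tau'$, and write $\vartheta=\theta(\tau',\cdot)$.

Let $F\subset B$ be a component of the fibre of $\mathcal B$. Its codimension in $B$ is $d=c-c'$, so $\dim F\ge2$. Put $\Sigma=\operatorname{Sing}\Xi$ and $j=\dim\Sigma$, with $j=-1$ if $\Sigma$ is empty. Proposition 5 gives
$$\tbinom{j+2}2\le c',\qquad\text{and hence }j\le k.\tag{3}$$

*Step 2: for every $b$ over $F$, the solutions $(x,u)\in\mathbb C^{g-1}\times\mathbb C^*$ of*
$$\vartheta(x)=\vartheta(x+b)=0,\qquad\nabla\vartheta(x)+u\,\nabla\vartheta(x+b)=0\tag{4}$$
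*form a set of dimension at least $k$.*

For a period matrix with blocks $\tau',b,t$, write $z=(x,\,y-t/2)$, $u=e^{2\pi iy}$ and $q=e^{2\pi it}$. Then
$$\theta(\tau,z)=\sum_{m\in\mathbb Z}q^{m(m-1)/2}\,u^m\,\theta(\tau',x+mb).$$
This extends holomorphically to $q=0$, with value $\vartheta(x)+u\vartheta(x+b)$. The singular locus of the limit is (4).

Let $Z_n\subset A_{\tau_n}$ be a component of $\operatorname{Sing}\Theta$ of dimension at least $k$. Consider the homomorphism
$$A_{\tau_n}\to\mathbb R/\mathbb Z,\qquad\tau_n\alpha+\beta\mapsto\alpha_g\qquad(\alpha,\beta\in\mathbb R^g).$$
Locally it is the imaginary part of a nonzero complex linear form. By (G) and the open mapping theorem, it is an open map on the normalization of $Z_n$. Since $Z_n$ is compact, it maps $Z_n$ onto $\mathbb R/\mathbb Z$.

We can therefore choose a point of $Z_n$ with $\alpha_g=-\frac12$ and with all other coordinates of $\alpha$ and $\beta$ in $[0,1]$. The coordinates $(x,y)$ of these points are bounded, so a subsequence converges. Apply upper semicontinuity of fibre dimension to the analytic set $\{\theta=\partial_x\theta=\partial_u\theta=0\}$ over the parameters $(\tau',b,q)$. It shows that (4) has dimension at least $k$ at the limit point.

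*Step 3: $d\ge k+1$.*

Let $\mathcal G:\Xi\setminus\Sigma\to\mathbb P^{g-2}$ be the Gauss map. Its fibres are finite by (G), since a nonzero invariant $1$-form would vanish on any curve in a fibre. Put
$$T_b=\{x\in B:\ x,\ x+b\in\Xi\setminus\Sigma,\ \ \mathcal G(x)=\mathcal G(x+b)\}.$$
A solution of (4) lies either over $\Sigma\cap(\Sigma-b)$ or over $T_b$. In the second case $x$ determines $u$. So for each $b\in F$, either $\dim(\Sigma\cap(\Sigma-b))\ge k-1$ or $\dim T_b\ge k$.

Suppose that the first alternative holds for general $b\in F$. Then $j\ge k-1$, and the difference map $\Sigma\times\Sigma\to B$ gives
$$2j\ge(k-1)+(g-1-d).$$
By (3), either $j=k-1$ and $d\le k+1$, or $j=k$ and $d=0$. In both cases $g\le2k+1$. This contradicts $g\ge\binom{k+2}2+3$.

Hence some component of $\{(x,b):b\in F,\ x\in T_b\}$ dominates $F$ with fibres of dimension at least $k$. Differentiating $\vartheta(x)=\vartheta(x+b)=0$ along it gives
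$$\nabla\vartheta(x)\cdot dx=0,\qquad\nabla\vartheta(x+b)\cdot(dx+db)=0.$$
The two gradients are nonzero and proportional, so $\nabla\vartheta(x)\cdot db=0$.

Fix a general $b\in F$. Since $\dim F>0$, we may take $b$ not to be a torsion point. Let $T\subset T_b$ be a component of the fibre of this family over $b$. Then $\mathcal G(T)$ lies in the projectivized conormal space of $F$ at $b$, which is a $\mathbb P^{d-1}$. Since $\mathcal G$ has finite fibres, $d-1\ge\dim T\ge k$.

*Step 4: conclusion.*

By Step 3,
$$c'=c-d\le\tbinom{k+1}2\le(g-1)-3.$$
By the induction hypothesis, $N'\not\subset N_{g-1,k-1}$. So $j\le k-2$.

Cutting the closure of $T$ by general hyperplanes now gives a complete irreducible curve $C$ disjoint from $\Sigma\cup(\Sigma-b)$. The set $T_b$ is closed in the complement of this union, so $C\subset T_b$.

On $\Xi\setminus\Sigma$ we have $\mathcal G^*\mathcal O(1)=\mathcal O(\Xi)$. Therefore $\mathcal O(\Xi)$ and its translate by $b$ have isomorphic restrictions to $C$. So $b$ lies in the kernel of
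$$B\cong\operatorname{Pic}^0(B)\to\operatorname{Pic}^0(\widetilde C),$$
where $\widetilde C$ is the normalization of $C$. This homomorphism is nonzero and $B$ is simple, so its kernel is finite. Thus $b$ is a torsion point, contrary to its choice. ∎
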